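\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Subconvexity for class group twists of spinor $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

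\begin{abstract}
We prove a subconvex bound for the central value of the spinor $L$-function of a fixed Siegel cusp form of degree 2, twisted by a class group character of an imaginary quadratic field of large discriminant. This gives a new bound for sums of Fourier coefficients over class groups.
\end{abstract}

\maketitle

\section{Introduction}

The periods of an automorphic form attached to a quadratic field are governed by central values of $L$-functions twisted by class group characters. For ${\rm GL}(2)$, bounds beyond convexity in terms of the discriminant go back to Duke \cite{Du} for the trivial character, and to Michel \cite{Mi} and Harcos--Michel \cite{HM} in general. They are the source of the equidistribution of Heegner points.

For ${\rm GSp}(4)$ the corresponding periods are sums of Fourier coefficients over a class group, and their squares are the weights in Kitaoka's version of the Petersson formula. With a fixed field and a varying form, this formula has led to local equidistribution \cite{KST} and, starting with Blomer's work \cite{Bl}, to moments of spinor $L$-functions at the central point; see also \cite{Wa, BD}. Blomer names subconvexity and non-vanishing as the typical goals of such an analysis, and obtains the latter. Here we obtain the former, for a fixed form and a varying field.\\

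To state the results, let
$$F(Z)=\sum_{T>0}a_F(T)(\det T)^{\frac k2-\frac34}\exp(2\pi i\tr(TZ))$$
be a cuspidal Hecke eigenform of even weight $k$ for ${\rm Sp}_4(\Z)$ that is not a Saito--Kurokawa lift. Let $K$ be the imaginary quadratic field of discriminant $-D$, let $\Lambda$ be a character of its class group $\Cl$, and let $\theta_\Lambda$ be the associated theta series of weight 1. The convolution $L(s,F\times\theta_\Lambda)$ of the spinor $L$-function with $\theta_\Lambda$ has degree 8 and conductor $D^4$. The convexity bound at the centre is therefore $D^{1+\varepsilon}$.

\begin{theorem}\label{thm1}
There is an absolute constant $\delta>0$ such that
$$L(1/2,F\times\theta_\Lambda)\ll_F D^{1-\delta}$$
for all $K$ and all $\Lambda$.
\end{theorem}

For genus characters the left hand side is a product $L(1/2,F\times\chi_{q_1})L(1/2,F\times\chi_{q_2})$ with $q_1q_2=-D$, of the kind averaged over $F$ in \cite[Theorem 2]{Bl}. For all other characters $\theta_\Lambda$ is cuspidal.

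We identify $\Cl$ with the classes of matrices $T$ of determinant $D/4$. The generalized B\"ocherer conjecture of \cite{DPSS}, proved by Furusawa and Morimoto \cite{FM}, states for $D>4$ that
$$\Bigl|\sum_{T\in\Cl}\Lambda(T)a_F(T)\Bigr|^2=c_F\,D^{1/2}L(1/2,F\times\theta_\Lambda)$$
with a constant $c_F>0$. Hence we obtain

\begin{cor}\label{cor}
For all $K$ and $\Lambda$ we have $\sum_{T\in\Cl}\Lambda(T)a_F(T)\ll_F D^{3/4-\delta/2}$.
\end{cor}

The sum has $D^{1/2+o(1)}$ terms. Kohnen's bound \cite{Ko} for a single term is $D^{7/18+\varepsilon}$, recently improved to $D^{1/3+\varepsilon}$ in \cite{X}. A termwise proof of Corollary \ref{cor} would need an exponent below $1/4$.

We use $F$ only through its transfer to ${\rm GL}(4)$, and we prove the following.

\begin{theorem}\label{thm3}
Let $\Pi$ be a cuspidal representation of ${\rm GL}_4(\A_\Q)$ such that $L(s,\wedge^2\Pi)$ has a pole at $s=1$. Suppose that $\Pi$ is unramified and tempered at every prime, and that its archimedean parameter restricts to the characters $(z/\bar z)^{\pm a}$, $(z/\bar z)^{\pm b}$ with $a>b>0$ in $\frac12+\Z$. Then $L(1/2,\Pi\times\theta_\Lambda)\ll_\Pi D^{1-\delta}$ with an absolute $\delta>0$.
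\end{theorem}

The transfer of $F$ has these properties by \cite{PSS} and \cite{We}, with $(a,b)=(k-3/2,1/2)$. So does the symmetric cube \cite{KS} of a holomorphic eigenform for ${\rm SL}_2(\Z)$.

The closest earlier result that we know is due to Assing and Blomer \cite{AB}. They prove subconvexity for a fixed Asai lift, which is of orthogonal type, twisted by forms of large level and trivial central character. Subconvexity on ${\rm U}(n+1)\times{\rm U}(n)$ for a \emph{fixed} quadratic extension has been established in several aspects by Nelson \cite{Ne1}, Marshall \cite{Ma} and Hu--Nelson \cite{HN}.\\

Let us outline the proof. The class group is a very small family for an $L$-function of conductor $D^4$, so we bound a product of three $L$-values instead. Base change to $K$ turns $\Pi\otimes\Lambda$ into a cusp form $\varphi$ on $G={\rm U}(2,2)$. Its period against an Eisenstein series $E$ on $H={\rm U}(2,1)$ satisfies, roughly,
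$$\Bigl|\int_{[H]}\varphi E\Bigr|^2\approx D^{-3}L(1/2,\Pi\times\theta_\Lambda)\,|L(1/2+i\tau,\Pi\times\theta_\Lambda)|^2 .$$
(Eisenstein series are used in the same way to produce powers of an $L$-function in \cite{Ne2}.) Both quotients have volume about $D^3$, and the Cauchy--Schwarz inequality recovers the convexity bound.

If $\varphi$ were a fixed bounded function, Venkatesh's method \cite{Ve} would now give a saving. But $\varphi$ varies with $D$, and $\varphi$ and $E$ might concentrate on the same small set. The main point of this paper is that the two centres prevent this: $|\varphi|$ is invariant under the centre of $G$, and $|E|$ under the centre of $H$. An upper bound in the spirit of Linnik's basic lemma (cf.\ \cite{EMV}) shows that the two actions together spread over the edges of a Hecke graph of $G$. Such a graph is an expander, so it has no small almost invariant sets. This argument fails on an explicit degenerate set, where we show that $E$ has little mass.

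We need small split primes. For every $\varepsilon>0$ and all sufficiently large $D$ we have
\begin{equation}\label{primes}
\#\{\ell\in[P,2P]\text{ prime}:\ \ell\text{ splits in }K\}\gg P/\log P\qquad(P\geq D^\varepsilon).
\end{equation}
This follows by the explicit formula from the theorem of the recent preprint \cite{OA} that Dirichlet $L$-functions have no zeros in $\Re s>7/8$. That theorem is used only through \eqref{primes}. Independently of it, our results hold along every sequence of fields satisfying \eqref{primes}.\\

\textbf{Notation and conventions.} Implied constants may depend on $\Pi$ and $\varepsilon$, the value of $\varepsilon$ may change from line to line, and $D$ is large. We write $\OO$, $\fd$, $\chi$ for the ring of integers, the different and the quadratic character of $K$, and $\psi$ for the standard character of $\A/\Q$. A hat denotes profinite completion. Quotients $[G]=G(\Q)\backslash G(\A)$ carry probability measures. Throughout,
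\begin{equation}\label{param}
\eta=10^{-5},\quad X=D^{\eta},\quad Q=X^8,\quad \Delta=X^{400},\quad I=[1/20,1/10].
\end{equation}

\section{The $L$-function and the unitary groups}

Since $\Pi$ is unramified, $\Pi\not\simeq\Pi\otimes\chi$, so the base change $\Pi_K$ is cuspidal \cite{AC}. Hence
$$L(s):=L(s,\Pi\times\theta_\Lambda)=L(s,\Pi_K\otimes\Lambda)$$
is entire, and the convexity bound reads
\begin{equation}\label{convex}
D^{2s-1}L(s)\ll D^{1+\varepsilon}\qquad(|s-1/2|\leq1/2).
\end{equation}
The Asai $L$-functions of $\Pi_K\otimes\Lambda$ are
$$L(s,{\rm As}^-)=L(s,\wedge^2\Pi)L(s,{\rm sym}^2\Pi\otimes\chi),\qquad L(s,{\rm As}^+)=L(s,{\rm sym}^2\Pi)L(s,\wedge^2\Pi\otimes\chi).$$
The first has a pole at $s=1$. The second is $\ll D^\varepsilon$ there, as $\wedge^2\Pi$ is automorphic \cite{Ki} and tempered.

Let $J$ be the symplectic form on $\Z^4$ with symplectic basis $x,y,x',y'$, so $J(x,y)=J(x',y')=1$. Put
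$$V=K^4,\quad \LL=\OO^4,\quad \langle v,w\rangle=J(\bar w,v)/\sqrt{-D},\quad q(v)=\langle v,v\rangle.$$
Write $\OO=\Z+\Z\omega$ with $\omega-\bar\omega=\sqrt{-D}$. Then $q(v_1+\omega v_2)=J(v_1,v_2)$ for $v_1,v_2\in\Q^4$. Thus $(\LL,q)$ is the even unimodular lattice of signature $(4,4)$ for every $D$. The vectors $e=x'+\omega y'$ and $e'=x'+\bar\omega y'$ are orthogonal, with $q(e)=1$ and $q(e')=-1$. Let
$$W=e^\perp,\qquad \MM=\LL\cap W=\OO x+\OO y+\OO e'.$$
The projection of $\LL$ to $Ke$ is $\fd^{-1}e$. Its projection to $W$ is the dual lattice $\MM^*=\OO x+\OO y+\fd^{-1}e'$ with respect to $\tr\langle\,,\rangle$.

We give $V_\R$ the Euclidean norm for which $\sqrt D x,y,e',e$ is an orthonormal $\mathbb C$-basis. The Gram matrix of $\langle\,,\rangle$ in this basis does not depend on $D$, and all archimedean objects are chosen in these coordinates, independently of $D$. Note that $\covol\MM\asymp D^{1/2}$.

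Let $G={\rm U}(V)$, $H={\rm U}(W)$ and $\T={\rm U}(1)$. Let $U=\prod_pU_p$ be the stabilizer of $\hat\LL$ in $G(\A_f)$. Since $U_p\supseteq{\rm Sp}_4(\Z_p)$, the group $U$ is transitive on $\{v\in\hat\LL:q(v)=1\}$. The quotient $[H]/(U\cap H)$ has $\ll D^{1/2+\varepsilon}$ connected components, each of volume $\ll D^{5/2+\varepsilon}$ by the volume formula for Picard modular groups \cite{Pr}. Therefore
\begin{equation}\label{volume}
\vol(U\cap H(\A_f))\gg D^{-3-\varepsilon}.
\end{equation}

For $t_1,t_2\in\T(\A)$ let $d(t_1,t_2)\in G(\A)$ act by $t_1$ on $W$ and by $t_2$ on $Ke$. The centre of $G$ consists of the elements $d(t,t)$. The centre of $H$ consists of the elements $d(t,1)$, and we abbreviate $h\,d(t,1)$ to $ht$. To $g\in[G]$, $h\in[H]$, $t\in[\T]$ we attach the lattices
$$\LL_g=g_\infty^{-1}(V\cap g_f\hat\LL),\qquad \MM_h=\LL_h\cap W_\R,\qquad \ft=t_\infty^{-1}(K\cap t_f\hat\OO).$$
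The lattice $\ft$ is a rotated ideal of norm 1. Its class is uniformly distributed in $\Cl^2$, a group of order $D^{1/2+o(1)}$.

\section{The period formula}

Let $B\subset H$ be the stabilizer of $Kx$, with unipotent radical $N$. Its Levi factor is generated by $T_0={\rm U}(Ke')$ and the elements $m(a):x\mapsto ax$, $y\mapsto\bar a^{-1}y$. For $h\in H(\A)$ define $\fa(h)$ by $Kx\cap h_f\hat\MM=\fa(h)x$, and let $c(h)$ be the covolume of $h_\infty^{-1}\fa(h)x$. Then $c(m(a)h)=|a|^{-1}c(h)$ and $c(1)=1/(2\sqrt D)$.

Let $f$ be a function on $T_0N(\A)\backslash H(\A)$ with $f(m(a)h)=|a|f(h)$. We let $\|f\|^2$ be the integral of $|f|^2$ over the part of $B(\Q)\backslash H(\A)$ where $1\leq c<2$. Put
$$f_s=(2\sqrt D\,c)^{-s}f,\qquad E(h,s)=\sum_{\gamma\in B(\Q)\backslash H(\Q)}f_s(\gamma h).$$
For $\tau\in I$ we write $E=E(\cdot,i\tau)$, denote its constant term by $E_N$, and define
\begin{equation}\label{defu}
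u(h)=E(h)-\sum_{\gamma\in B(\Q)\backslash H(\Q),\ c(\gamma h)\leq\Delta}E_N(\gamma h).
\end{equation}
These functions are invariant under the centre of $H$. Let $S=\{\infty\}\cup\{p\mid D\}$ and $S_0=\{\infty\}\cup\{p\mid D,\ p\leq p_0\}$, where $p_0$ is a large absolute constant.

\begin{lemma}\label{period}
There are a cusp form $\varphi$ on $G$ with unitary central character and a function $f$ as above, both factorizable and of norm $1$, with the following properties. Outside $S_0$ they are invariant under $U_p$ and $U_p\cap H$ respectively. At $S_0$ their components are finite under maximal compact subgroups and belong to a finite list independent of $D$ and $\Lambda$. Finally,
$$\Bigl|\int_{[H]}\varphi u\Bigr|^2\gg D^{-3-\varepsilon}|L(1/2)|\,|L(1/2+i\tau)|^2$$
for all $\tau\in I$ with $|L(1/2+i\tau)|\geq D^{1/2}$.
\end{lemma}

\textbf{Proof.} The group $G$ is quasi-split, and $\Pi_K\otimes\Lambda$ is a simple generic parameter for it. By \cite{Mo}, any choice of members $\pi_v$ of the local $L$-packets, unramified outside $S$, gives a tempered cuspidal representation $\pi=\otimes\pi_v$. We take $\varphi\in\pi$.

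We first recall the formula for $\mathcal P(s)=\int_{[H]}\varphi E(\cdot,s)$. It is \cite[Theorem 1.2.4.1]{BPC}, but that theorem is stated for regular inducing characters, so we indicate how it follows from the formula for Bessel periods. Let $N_G$ be the unipotent radical of the stabilizer of $Kx$ in $G$. The map $n\mapsto\langle ny,e\rangle$ identifies $N_G/N$ with $K$. Let $\mathcal B(\varphi)$ be the integral of $\varphi$ over $[T_0N_G]$ against the character $\bar\psi(\tr\langle ny,e\rangle)$. The corresponding regularized local integral of a matrix coefficient $\langle\pi_v(\cdot)\varphi_v,\varphi_v'\rangle$ has the form $\mathcal B_v(\varphi_v)\overline{\mathcal B_v(\varphi_v')}$, and $\mathcal B_v\neq0$ if $\pi_v$ has a Bessel model \cite{BP2}. Unfolding $E$ and expanding along $N_G/N$ gives
$$\mathcal P(s)=\int_{T_0N(\A)\backslash H(\A)}\mathcal B(\pi(h)\varphi)f_s(h)\,dh$$
for large $\Re s$. This is a constant times a product of local integrals $Z_v(s)$ formed with $\mathcal B_v$, each absolutely convergent in $\Re s>-1/2$. By \cite{JZ} and \cite[\S8]{BPC} the unramified part is
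$$Z^S(s)=\frac{L^S(1/2+s)}{\zeta_K^S(1+s)L^S(1+2s,\chi)}.$$
Fourier inversion on $N_G/N$ gives, for compatible measures,
$$\int_{T_0N(\Q_v)}\langle\pi_v(r)\varphi_v,\varphi_v'\rangle dr=\int_{K_v^\times}\mathcal B_v(m(a)\varphi_v)\overline{\mathcal B_v(m(a)\varphi'_v)}\,\frac{d^\times a}{|a|^{2}}.$$
After unfolding the inner product on the induced representation this becomes the local identity (cf.\ \cite[\S8]{BPC})
\begin{equation}\label{local}
|Z_v(i\tau)|^2=\int_{H(\Q_v)}\langle h\varphi_v,\varphi_v\rangle\langle hf_{v,i\tau},f_{v,i\tau}\rangle\,dh.
\end{equation}
For $v\in S$ we scale $Z_v$ so that \eqref{local} holds with unit vectors, with $\vol(U_p\cap H)=1$, and with the fixed measure at $\infty$. The Ichino--Ikeda formula for $\mathcal B$ \cite[Theorem 1.3.6.1]{BPC} then gives
\begin{equation}\label{euler}
\mathcal P(s)=\mathcal A\,Z^S(s)\prod_{v\in S}Z_v(s),\qquad
|\mathcal A|^2\asymp\frac{\vol(U\cap H(\A_f))\,L^S(1/2)}{L^S(1,{\rm As}^+)\,{\rm res}_{s=1}\zeta_K^S(s)}.
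\end{equation}
By \eqref{volume} we have $|\mathcal A|^2\gg D^{-3-\varepsilon}|L(1/2)|$.

Next we choose the local data. Let $v\in S_0$. By the local Gan--Gross--Prasad theorem \cite{BP1, BP2, Xu}, one member of the Vogan packet has a Bessel model. It lives on an isotropic Hermitian space, whose discriminant is that of the split space precisely when the root number of $(\Pi_K\otimes\Lambda)_v$, for an additive character of $K_v/\Q_v$, is $+1$. At a prime the parameter is the sum of a representation and its conjugate dual, so the root number is $+1$. At $\infty$ it is the product of the signs of $\pm a,\pm b$, again $+1$. Hence this member is a representation $\pi_v$ of $G(\Q_v)$.

By convolving $\varphi_v$ along $N_G$ we can make $a\mapsto\mathcal B_v(m(a)\varphi_v)$ a bump function near $1$. If $f_v$ is concentrated near $B(\Q_v)$, then $Z_v(i\tau)\neq0$ on $I$. At $\infty$ we approximate by finite vectors. Only finitely many local situations occur, since $\Lambda$ takes the values $\pm1$ at ramified primes.

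For $p\in S\setminus S_0$ the packet contains the constituents of a unitary unramified principal series, and we take the spherical vectors $\varphi_p$, $f_p$. The group $H(\Q_p)$ is the union of the double cosets under $U_p\cap H$ of the elements $m(\varpi^j)t_0$, where $\varpi$ is a uniformizer of $K_p$, $j\geq0$, and $t_0$ runs over the two classes of $T_0(\Q_p)$ modulo $U_p$. Such a double coset has volume $\ll p^{2j}$. By Macdonald's formula the two matrix coefficients in \eqref{local} are $\ll(1+j)^{O(1)}p^{-3j/2}$ and $\ll(1+j)p^{-j}$, and the first is $\ll p^{-3/2}$ if $j=0$ and $t_0\notin U_p$. Hence
$$|Z_p(i\tau)|^2=1+O(p^{-1/2})\qquad(\tau\in\R).$$
The group $N_G\cap U_p$ maps onto $\fd_p^{-1}$, so $\mathcal B_p(m(a)\varphi_p)=0$ unless $a$ is integral. Thus $Z_p$ is a power series in $p^{-s}$, and its coefficients are bounded.

We conclude that $|\mathcal P(i\tau)|\gg D^{-\varepsilon}|\mathcal A\,L(1/2+i\tau)|$ on $I$. Moreover $\mathcal P(s)=\mathcal AZ_\infty(s)\sum_nb(n)n^{-s}$ with $\sum_n|b(n)|n^{-\sigma}\ll D^\varepsilon$ for $\sigma=1/2+\varepsilon$.

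It remains to treat the subtracted sum in \eqref{defu}. We have $E_N=f_{i\tau}+\tilde f_{-i\tau}$, where $\tilde f$ has norm 1, is spherical outside $S_0$, and lies in a fixed finite-dimensional space at $S_0$. Both terms unfold as above, with the extra condition $c\leq\Delta$. For the $n$-th term of the Dirichlet series this restricts the archimedean integral to $|a_\infty|\geq n/(2\sqrt D\Delta)$. By Rankin's trick the total is
$$\ll|\mathcal A|(\sqrt D\Delta)^\sigma\sum_n|b(n)|n^{-\sigma}\ll|\mathcal A|D^{1/3}.$$
This is negligible compared with $\mathcal P(i\tau)$ if $|L(1/2+i\tau)|\geq D^{1/2}$. \qed

\section{Interlude: Hermitian lattices}

A \emph{line} or \emph{plane} in $\MM_h$ is a primitive $\OO$-submodule of rank 1 or 2. Let $b_1(h)$ and $b_2(h)$ be the least covolumes of a line and of a plane. They are invariant under the centre of $H$. We call $h$ \emph{generic} if $b_1(h),b_2(h)>\Delta$. The isotropic lines correspond to $\gamma\in B(\Q)\backslash H(\Q)$ and have covolumes $c(\gamma h)$.

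\begin{lemma}\label{lines}
{\rm (a)} Anisotropic lines have covolume $\gg D^{1/2}$, non-degenerate planes have covolume $\gg1$, and degenerate planes have covolume $\gg D^{1/2}b_1$.

{\rm (b)} If two distinct isotropic lines have covolumes $c_1,c_2$, then $c_1c_2\gg1$ and $b_2\leq c_1c_2$. For $C\geq1$ there are $O(C^4)$ isotropic lines of covolume at most $C$.

{\rm (c)} If two distinct planes have covolume at most $C$, then $b_1\ll C^2D^{-1/2}$.
\end{lemma}

\textbf{Proof.} The discriminant of $q$ on a sublattice is an integer of size $O(\covol^2)$, and on a line it is divisible by $D$. This gives the first two claims. A degenerate plane is orthogonal to an isotropic line $l$, and its covolume is $\asymp\covol(\MM_h)\covol(Kl\cap\MM_h^*)$. A vector of $\MM_h^*$ on which $q$ is integral lies in $\MM_h$, as one sees locally from the description of $\MM^*$. So $Kl\cap\MM_h^*=l$, and (a) follows.

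Two isotropic lines at angle $\alpha$ span a non-degenerate sublattice of covolume $c_1c_2\sin^2\alpha$. Hence those of covolume at most $C$ are $\gg1/C$ apart in $\mathbb P^2(\mathbb C)$, which gives (b). Part (c) follows from the inequality
\begin{equation}\label{submod}
\covol(A\cap A')\covol(A+A')\leq\covol(A)\covol(A'),
\end{equation}
valid for the lattice points in any two rational subspaces $A,A'$. \qed\\

We now show that short vectors are rare along an orbit of the centre. Put
$$n_h(R)=\int_{[\T]}\#\{0\neq w\in\MM_{ht}:\|w\|\leq R\}\,dt.$$
The proof uses a height function in the manner of Eskin, Margulis and Mozes \cite{EMM}.

\begin{lemma}\label{nondiv}
If $b_1(h)\geq D^{-2}$, $R\geq1$ and $1\leq Y\leq D$, then
$$n_h(R)\ll D^\varepsilon\frac{R^6}{Y}\max\Bigl(1,\frac{Y^2}{b_1},\frac{Y^4}{b_2},\frac{Y^6}{D^{1/2}}\Bigr).$$
In particular $n_h(R)\ll D^\varepsilon R^6X^{-100}$ for generic $h$.
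\end{lemma}

\textbf{Proof.} At the cost of a factor $D^\varepsilon$ we may average over the lattices $\MM^\fa=(\Nm\fa)^{-1/2}\fa\MM_h$ with $\fa\in\Cl$. The form $q$ is integral on each of them, and the covolume of a $K$-subspace does not depend on $\fa$. Let $\lambda_1\leq\dots\leq\lambda_6$ be the successive minima of $\MM^\fa$. We have
\begin{equation}\label{minima}
\lambda_1^2\gg b_1D^{-1/2},\qquad\lambda_3\gg1.
\end{equation}
The first bound holds because $\covol(\OO w)\asymp D^{1/2}\|w\|^2$. The second holds because very short vectors span a totally isotropic subspace, and $q$ has signature $(2,4)$ on $W_\R$. So $\MM^\fa$ has $\ll R^6\Omega(\fa)/Y$ non-zero vectors of length at most $R$, where
$$\Omega(\fa)=\max(1,Y/\lambda_1)\max(1,1/\lambda_2).$$

Let $P=D^\varepsilon$, and let $\fl$ run over all split prime ideals with norm $\ell\in[P,2P]$. Passing from $\fa$ to $\fa\fl$ changes each $\lambda_i$ by a factor of at most $\ell^{1/2}$, hence $\Omega$ by a factor of at most $\ell$. For a $\Q$-subspace $A$ of dimension $r$ put
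$$w_\fa(A)=Y^rP^{3r^2}/\covol(A_\R\cap\MM^\fa).$$
Let $\mathcal F(\fa)$ be the maximum of $w_\fa(A)$ over all $A$, and $\mathcal F_0$ the maximum over $K$-subspaces, including $0$. Then $\Omega\ll\mathcal F$. We have $w_{\fa\fl}(A)=\ell^{r/2-r'}w_\fa(A)$, where $r'$ is the dimension of the image of $A_\R\cap\MM^\fa$ in $\MM^\fa/\fl\MM^\fa\simeq\mathbb F_\ell^3$. The factor $\ell^{r/2-r'}$ lies between $P^{-2}$ and $P^2$.

We claim that if $\mathcal F(\fa)>P^2\mathcal F_0$, then $\mathcal F(\fa\fl)<\mathcal F(\fa)$ for all but $O(\log D)$ ideals $\fl$. Only subspaces with $w_\fa(A)\geq P^{-2}\mathcal F(\fa)$ need to be considered. There are at most 7 of them, because they form a chain: if $A,A'$ were not nested, \eqref{submod} would give
$$w_\fa(A\cap A')w_\fa(A+A')\geq P^6w_\fa(A)w_\fa(A')>\mathcal F(\fa)^2.$$
None of them is a $K$-subspace, so $\dim_KKA>r/2$. By \eqref{minima} and $\covol(A_\R\cap\MM^\fa)\leq D^{O(1)}$, the $\OO$-module generated by $A_\R\cap\MM^\fa$ has index $D^{O(1)}$ in its saturation. If $\ell$ does not divide this index, then $r'=\dim_KKA$, and $w(A)$ decreases. This proves the claim.

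Now let $\mathcal F(\fa)>P^4\mathcal F_0$. By \eqref{primes} there are $\gg P/\log P$ ideals $\fl$ with $P^2\mathcal F_0<\mathcal F(\fa\fl)<\mathcal F(\fa)$. Applying the claim to $\fa\fl$ and $\bar\fl$, we see that each class arises from $O(\log D)$ such pairs $(\fa,\fl)$. Therefore
$$\frac P{\log P}\sum_{\mathcal F(\fa)>P^4\mathcal F_0}\Omega(\fa)^{1-\varepsilon}\ll P^{1-\varepsilon}\log D\sum_{\fa\in\Cl}\Omega(\fa)^{1-\varepsilon}.$$
So these classes contribute at most half of the full sum, and the average of $\Omega^{1-\varepsilon}$ is $\ll P^4\mathcal F_0$. Since $\Omega\leq D^{O(1)}$, the first bound follows. For the second take $Y=X^{100}$. \qed\\

The next lemma is our substitute for Linnik's basic lemma. We write $v_W$ for the projection of $v$ to $W_\R$.

\begin{lemma}\label{count}
Let $\nu\in\{0,1\}$, $0<r\ll1$, and let $\fq$ be an integral ideal. The average over $t_1,t_2\in[\T]$ of
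$$\#\{0\neq v\in\LL_{hd(t_1,t_2)}:\ q(v)=\nu,\ \|v\|\leq r,\ v_W\in\fq\MM^*_{ht_1}\}$$
is $\ll D^\varepsilon r^6(\Nm\fq)^{-3}\bigl(1+n_h(\Nm\fq/r)\bigr)+n_h(r)$.
\end{lemma}

\textbf{Proof.} Write $v=w+\alpha e$ with $\alpha\in\ft_2\fd^{-1}$. The terms with $\alpha=0$ contribute at most $n_h(r)$. Otherwise fix $t_1$ and $w$. Then $\alpha\ft_2^{-1}\fd$ is an integral ideal of the given norm $D(\nu-q(w))\ll D$, and it determines the class of $\ft_2$. By the divisor bound, the average number of $\alpha$ is $\ll D^{-1/2+\varepsilon}$.

By Poisson summation, a lattice $\Gamma\subset\R^6$ has $\ll r^6\covol(\Gamma)^{-1}\#\{w\in\Gamma^*:\|w\|\leq1/r\}$ points of length at most $r$. We apply this to $\Gamma=\fq\MM_{ht_1}^*$. It has covolume $\asymp(\Nm\fq)^3D^{-1/2}$, and its dual lies in $(\Nm\fq)^{-1}\MM_{ht_1}$. \qed

\section{Counting unit vectors}

Let $\varphi$ be as in Lemma \ref{period}, and let $G_0=\prod_{v\in S_0}G(\Q_v)$. There are a probability density $\kappa$ on $G_0$ and a bounded function $\vartheta$ such that $\varphi=\int\vartheta(g)\kappa(g)\varphi(\cdot\,g)\,dg$. We may take $\kappa$ to be the product of a fixed $\kappa_\infty\in C_c^\infty(G(\R))$ and the normalized characteristic functions of the groups $U_p$, $p\in S_0$. Let $\mathcal Z=[H]\times G_0$, with probability measure $dh\,\kappa(g)dg$. Functions on $[G]$ are evaluated at $z=(h,g)$ through $hg$. The centre of $H$ acts on $\mathcal Z$ by $zt=(ht,g)$ and preserves the measure.

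For each split prime $\ell\in[Q,2Q]$ choose a prime $\fl$ above it, and let $\mathcal Q$ be the set of these. Let $t_\fl\in\T(\Q_\ell)$ generate $\fl/\bar\fl$. For $\fl\neq\fl'$ in $\mathcal Q$ put $\fq=\bar\fl\fl'$ and $t_\fq=d(t_\fl^{-1}t_{\fl'},1)$. In $G(\Q_\ell)\simeq{\rm GL}_4(\Q_\ell)$ we may take $d(t_\fl,1)={\rm diag}(\ell,\ell,\ell,1)$. Hence $U_\fq=U\cap t_\fq Ut_\fq^{-1}$ is the stabilizer of the line $\OO e$ modulo $\fq$, and $[U:U_\fq]\asymp(\Nm\fq)^3$. We also allow $\fq=1$.

If $\phi$ is a function on $[G]$ that is invariant under the part of $U_\fq$ outside $S_0$, then unfolding gives
\begin{equation}\label{push}
\int_{\mathcal Z}\phi=\int_{[G]}\phi\rho_\fq,\qquad
\rho_\fq(g)=[U:U_\fq]\sum_{\substack{v\in V,\ q(v)=1\\ g_f^{-1}v\in\hat\OO e+\fq\hat\LL}}\kappa^H(g_\infty^{-1}v).
\end{equation}
Here $\kappa^H(g^{-1}e)$ is a constant multiple of $\int_{H(\R)}\kappa_\infty(hg)dh$. To find the constant we use the Siegel--Weil formula \cite{Wei}: for a Hermitian space $W'$ of dimension at least 3, $\nu\in\Q$ and a Schwartz--Bruhat function $\Psi$,
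\begin{equation}\label{SW}
\int_{[{\rm U}(W')]}\sum_{\substack{0\neq w\in W'\\ q(w)=\nu}}\Psi(h^{-1}w)\,dh=\int_\A\int_{W'(\A)}\Psi(w)\psi\bigl(\beta(q(w)-\nu)\bigr)dw\,d\beta.
\end{equation}
Since $\int\rho_1=1$ and $(\LL,q)$ does not depend on $D$, the case $W'=V$ shows that $\kappa^H$ does not depend on $D$.

We write $\rho=\rho_1$, and we let $\bar\rho_\fq$ be the average of $\rho_\fq$ over the centre of $G$. If $\phi$ is invariant under this centre, then \eqref{push} holds with $\bar\rho_\fq$ in place of $\rho_\fq$. We need upper bounds for $\bar\rho_\fq$ on every orbit of the centre of $H$, and an asymptotic formula in mean square.

\begin{lemma}\label{pointwise}
Let $z=(h,g)$ with $g$ in the support of $\kappa$. Then
\begin{equation}\label{pw1}
\int_{[\T]}\bar\rho(zt)\,dt\ll\varrho(h):=\begin{cases}D^\varepsilon(1+1/b_1(h)),&b_1(h)\geq D^{-2},\\ D/b_1(h),&b_1(h)<D^{-2}.\end{cases}
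\end{equation}
If $h$ is generic, then
\begin{equation}\label{pw2}
\int_{[\T]}\bar\rho_\fq(zt)\,dt\ll D^\varepsilon,\qquad\int_{[\T]}(\bar\rho\one_{\bar\rho>X})(zt)\,dt\ll D^\varepsilon X^{-1/2}.
\end{equation}
\end{lemma}

\textbf{Proof.} By Lemma \ref{count} with $\nu=1$ and $r\asymp1$,
$$\int_{[\T]}\bar\rho_\fq(zt)\,dt\ll D^\varepsilon\bigl(1+n_h(O(\Nm\fq))\bigr)+(\Nm\fq)^3n_h(O(1)).$$
For $\fq=1$ we apply Lemma \ref{nondiv} with $Y=1$, noting that $b_2\gg\min(1,b_1)$ by Lemma \ref{lines}(a). If $b_1<D^{-2}$ we use \eqref{minima} instead. This gives \eqref{pw1}. The first bound in \eqref{pw2} follows from Lemma \ref{nondiv}, since $\Nm\fq\ll X^{16}$.

For the last bound, note that $\bar\rho\one_{\bar\rho>X}$ is at most twice the central average of $\rho\one_{\rho>X/2}$. The fifth minimum of any lattice $\LL_{g'}$ is $\gg1$, because $q$ has signature $(4,4)$. So for $r\leq1$ this lattice has $\gg r^4\rho(g'g)$ points of length at most $r$. Take $r$ to be a large constant times $X^{-1/4}$. Then
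$$(\rho\one_{\rho>X/2})(g'g)\ll r^{-4}\#\{0\neq v\in\LL_{g'}:\|v\|\leq r\}.$$
These vectors are isotropic. Lemma \ref{count} with $\nu=0$ and Lemma \ref{nondiv} give the bound $D^\varepsilon r^{-4}(r^6+X^{-100})$. \qed

\begin{lemma}\label{variance}
We have $\|\bar\rho\|_2\ll1$ and $\|\bar\rho_\fq-\bar\rho\|_2^2\ll D^{-1/17}$.
\end{lemma}

\textbf{Proof.} Put $\rho'=\rho_\fq-\rho$. Its average over $U$ vanishes, so by \eqref{push}
$$\|\bar\rho_\fq-\bar\rho\|_2^2=\int_{[\T]}\Sigma(t)\,dt,\qquad\Sigma(t)=\int_{\mathcal Z}\rho'(d(t,t)z)\,dz.$$
We absorb $d(t,1)$ into $h$ and obtain
$$\Sigma(t)=\sum_{\alpha\in K}\int_{[H]}\sum_{\substack{w\in W\\ q(w)=1-\Nm\alpha}}\Phi(h^{-1}w+t^{-1}\alpha e)\,dh.$$
Here $\Phi=\Phi_\infty\Phi_f$, with a fixed $\Phi_\infty\in C_c^\infty(V_\R)$ and $\Phi_f=[U:U_\fq]\one_{\hat\OO e+\fq\hat\LL}-\one_{\hat\LL}$. The terms $w=0$ contribute $O(Q^6)$, and they occur only if $\ft$ contains a vector of length 1. By \eqref{SW} and $\vol\hat\MM=D^{-1/2}$, the other terms give
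\begin{equation}\label{singular}
D^{-1/2}\sum_{m\geq1}\ \sum_{\alpha\in K\cap t_f\hat\fd^{-1}}\mathcal J(t_\infty^{-1}\alpha)A_m(t_f^{-1}\alpha).
\end{equation}
The singular integral $\mathcal J$ is a fixed compactly supported function. It is Lipschitz, because the archimedean inner integral in \eqref{SW} decays like $|\beta|^{-3}$. The term $A_m(\alpha)$ is the mean of
$$\Phi_f(v)\sum_{a\in(\Z/m\Z)^\times}\exp\bigl(2\pi i\,a(q(v)-1)/m\bigr)$$
over the vectors $v\in\hat\LL$ with $e$-coordinate $\alpha$, which form a coset of $\hat\MM$. It is periodic modulo $m\Nm\fq\cdot\hat\fd^{-1}$. A normalized quadratic Gauss sum modulo $m$ in six variables with discriminant $D$ is $\ll m^{-3}(m,D)^{1/2}$. The congruence condition multiplies the form by $\Nm\fq$ and costs at most $(\Nm\fq)^3$. Thus $A_m\ll Q^6m^{-3/2}$.

The sum over $m$ of the means of $A_m$ is the singular series of $\Phi_f$ for $q(v)=1$. It vanishes, since $\Phi_f$ has integral zero against the $U$-invariant measure on $\{v\in\hat\LL:q(v)=1\}$.

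Suppose that $\ft$ has no non-zero vector shorter than $D^{1/8}$. Then $\ft\fd^{-1}$ has covering radius $\ll D^{-1/8}$. We compare the sum over each residue class in \eqref{singular} with an integral. The main terms cancel, and
$$\Sigma(t)\ll Q^6\sum_mm^{-3/2}\min(1,mQ^2D^{-1/8})\ll Q^7D^{-1/16}.$$
For the remaining $t$, the class of $\ft^{-1}$ contains an integral ideal of norm less than $D^{1/4}$, so they have measure $\ll D^{-1/4+\varepsilon}$. For every $t$ the sum \eqref{singular} has $\ll D^{1/2}$ terms $\alpha$, whence $\Sigma(t)\ll Q^6$. This proves the second bound. The same trivial estimate with $\Phi_f=\one_{\hat\LL}$ proves the first. \qed

\section{The two centres}

This section contains the main estimate.

\begin{lemma}\label{main}
Let $u_0$ be a function on $[H]$ that is invariant under the centre. Then
\begin{equation}\label{trivial}
\Bigl|\int_{[H]}\varphi u_0\Bigr|^2\ll\int_{[H]}|u_0|^2\varrho.
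\end{equation}
If $u_0$ is supported on generic points, then
\begin{equation}\label{saving}
\int_{[H]}\varphi u_0\ll D^\varepsilon X^{-1/4}\|u_0\|_2.
\end{equation}
\end{lemma}

\textbf{Proof.} The integral equals $\int_{\mathcal Z}\vartheta u_0\varphi$. By \eqref{push} we have $\int_{\mathcal Z}|\varphi|^2/\bar\rho\leq1$. So \eqref{trivial} follows from the Cauchy--Schwarz inequality and \eqref{pw1}.

For \eqref{saving} we need the expansion of Hecke graphs. On functions invariant under $U_p$ for all $p\notin S_0$, let $\mathcal T_\fq$ be the Hecke operator of $t_\fq$, normalized by $\mathcal T_\fq1=1$. Let ${\rm pr}$ be the projection onto functions of $\det g$. By strong approximation these are exactly the ${\rm SL}_4(\Q_\ell)$-invariant functions. The uniform bound for matrix coefficients in \cite[Theorem 1.1]{Oh} therefore gives
\begin{equation}\label{gap}
\|\mathcal T_\fq(\phi-{\rm pr}\,\phi)\|_2\ll Q^{-1/2}\|\phi\|_2=X^{-4}\|\phi\|_2.
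\end{equation}
If $|\phi|$ is also invariant under the centre of $G$, then ${\rm pr}\,|\phi|$ lives on the group $\T(\Q)\backslash\T(\A)/\T(\A)^4\prod_{p\nmid D}\T(\Z_p)$. This has order $\ll D^\varepsilon$ by genus theory, so
\begin{equation}\label{proj}
\|{\rm pr}\,\phi\|_\infty\ll D^\varepsilon\|\phi\|_1.
\end{equation}

Assume $\|u_0\|_2=1$. We split $\varphi=\varphi_1+\varphi_2+\varphi_3$, where
$$\varphi_1=\varphi\one_{|\varphi|\leq X^3},\qquad\varphi_2=\varphi\one_{|\varphi|>X^3}\one_{\bar\rho\leq X},\qquad\varphi_3=\varphi\one_{|\varphi|>X^3}\one_{\bar\rho>X}.$$
All three have the central character of $\varphi$, and $\|\varphi_2\|_1+\|\varphi_3\|_1\leq X^{-3}$. The argument for \eqref{trivial}, with the second bound of \eqref{pw2}, shows that $\varphi_3$ contributes $\ll D^\varepsilon X^{-1/4}$. For $j=1,2$ the invariance of $u_0$ allows us to replace $\varphi_j(z)$ by
$$S_j(z)=\frac1{\#\mathcal Q}\sum_{\fl\in\mathcal Q}\varphi_j(zt_\fl).$$

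Consider first the bounded part. In $\int_{\mathcal Z}|S_1|^2$ the diagonal contributes at most $X^6/\#\mathcal Q\ll X^{-1}$. By \eqref{push} and Lemma \ref{variance}, an off-diagonal term equals
$$\int_{[G]}\varphi_1(g)\overline{\varphi_1(gt_\fq)}\,\bar\rho_\fq(g)\,dg=\langle\varphi_1\bar\rho,\mathcal T_\fq\varphi_1\rangle+O(X^6D^{-1/34}).$$
We have ${\rm pr}\,\varphi=0$ by cuspidality, so \eqref{proj} gives $\|{\rm pr}\,\varphi_1\|_\infty\ll D^\varepsilon X^{-3}$. Also $\|\varphi_1\bar\rho\|_1\ll1$ and $\|\varphi_1\bar\rho\|_2\ll X^3$. By \eqref{gap} the inner product is $\ll X^{-1}$. Hence $\varphi_1$ contributes $\ll X^{-1/2}$.

Finally we treat the large values. Put $\phi=|\varphi_2|$. Call a pair $(\fl,\fl')$ \emph{light} at $z$ if $\fl\neq\fl'$ and $\bar\rho_\fq(zt_\fl)\leq X^3$. Let $\beta(z)$ be the proportion of pairs that are not light at $z$. By the Cauchy--Schwarz inequality, $|S_2|^2\leq S'+\beta^{1/2}S''$, where
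$$S'(z)=\frac1{(\#\mathcal Q)^2}\sum_{(\fl,\fl')\text{ light}}\phi(zt_\fl)\phi(zt_{\fl'}),\qquad S''(z)=\frac1{\#\mathcal Q}\sum_{\fl}\phi(zt_\fl)^2.$$
By \eqref{push}, \eqref{gap} and \eqref{proj},
$$\int_{\mathcal Z}S'\leq X^3\max_{\fq\neq1}\langle\phi,\mathcal T_\fq\phi\rangle\ll X^3(X^{-4}+D^\varepsilon X^{-6})\ll X^{-1},\qquad\int_{\mathcal Z}S''=\int_{[G]}\phi^2\bar\rho\leq X.$$
The function $u_0$ is constant on orbits of the centre of $H$. On each generic orbit, the first bound in \eqref{pw2} and Markov's inequality show that $\beta$ has mean $\ll D^\varepsilon X^{-3}$. By H\"older's inequality,
$$\int_{\mathcal Z}|u_0S_2|\leq\Bigl(\int_{\mathcal Z}S'\Bigr)^{1/2}+\Bigl(\int_{\mathcal Z}|u_0|^2\beta\Bigr)^{1/4}\Bigl(\int_{\mathcal Z}S''\Bigr)^{1/2}\ll D^\varepsilon X^{-1/4}.$$
This proves \eqref{saving}. \qed

\section{The mass of the Eisenstein series}

It remains to show that $u$ is small at non-generic points. By Lemma \ref{lines}(b) there is an absolute $c_0>0$ such that each $\MM_h$ has at most one line of covolume less than $c_0$. The Maass--Selberg relation therefore applies to the truncation at $c_0$.

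By the Gindikin--Karpelevich formula, the intertwining operator acts on $f$ as a product of three factors: the quotient $\zeta_K(s)L(2s,\chi)/\zeta_K(1+s)L(1+2s,\chi)$, a term $C_1C_2^s$ with $\log C_2\ll\log D$, and normalized operators at $S_0$ from a finite list. Its logarithmic derivative on $iI$ is thus $\ll D^\varepsilon$. On each dyadic range of $c$ the function $E_N$ has $L^2$-mass $O(1)$. We obtain
\begin{equation}\label{MS}
\int_{[H],\ b_1\geq1/D}|E|^2+\int_{B(\Q)\backslash H(\A),\ c<c_0}|E-E_N|^2\ll D^\varepsilon.
\end{equation}
The same holds for any fixed derivative of $E$ under the Lie algebra of $H(\R)$.

At a split prime $\ell$, cosets modulo $U_\ell\cap H$ correspond to lattices in $\Q_\ell^3$. A \emph{step} replaces such a lattice by a sublattice or superlattice of index $\ell$. It changes the covolume of each $K$-subspace by a factor of at most $\ell$. Both $E$ and $E_N$ are eigenfunctions of the sum over sublattices, and of the sum over superlattices, with eigenvalue
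\begin{equation}\label{eigen}
\ell\,(1+2\cos(\tau\log\ell)).
\end{equation}
The next two lemmas use the principle that a Hecke eigenfunction passes its mass on to its neighbours, as in \cite{BL}.

\begin{lemma}\label{planes}
Let $P=\Delta^8$, and let $(\Gamma,\mathcal E)$ be $(H(\Q),E)$ or $(B(\Q),E_N)$. Let $\mathcal S\subset\Gamma\backslash H(\A)$ be a $(U\cap H)$-invariant set on which $b_1\geq1/P$ and $b_2\leq P$. Let $\mathcal S^+$ be the set of points within two steps of $\mathcal S$ at some split prime in $[P,2P]$. Then
$$\int_{\mathcal S}|\mathcal E|^2\ll D^\varepsilon P^{-1}\int_{\mathcal S^+}|\mathcal E|^2.$$
\end{lemma}

\textbf{Proof.} On $\mathcal S^+$ we have $b_1\geq P^{-4}$ and $b_2\leq P^4$. Since $P^{12}<D^{2/5}$, Lemma \ref{lines} shows that there is a unique plane $A$ of covolume at most $P^4$, and that it is non-degenerate. Let $\iota(h)$ be the index of $A\oplus A^\perp$ in $\MM_h$. Then $\iota(h)\ll P^8$, so it has $O(1)$ prime factors in $[P,2P]$.

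Let $h\in\mathcal S$ and $\ell\nmid\iota(h)$. The lattice $M\subset\Q_\ell^3$ of $h$ decomposes as $\Z_\ell v\oplus M_0$, according to $A^\perp\oplus A$. Let $M'$ run over the $\ell^2-1$ sublattices of index $\ell$ that contain neither $v$ nor $M_0$. Each $M'$ meets $\Q_\ell v$ in $\ell\Z_\ell v$ and projects onto $\Z_\ell v$, and $M$ is the sum of the two projections of $M'$.

Every other superlattice $M''\neq M$ of $M'$ also meets $\Q_\ell v$ in $\ell\Z_\ell v$. Among these, $\ell$ project onto $\Z_\ell v$ (type 1) and $\ell^2$ project onto $\ell^{-1}\Z_\ell v$ (type 2). In particular $\ell\mid\iota$ at $M'$ and at $M''$. The eigenvalue equation at $M'$ gives
$$|\mathcal E(M)|\leq3\ell\,|\mathcal E(M')|+\sum_{M''}|\mathcal E(M'')|.$$
We average over $M'$ and apply the Cauchy--Schwarz inequality to get
$$|\mathcal E(M)|^2\ll\sum_{M'}\Bigl(|\mathcal E(M')|^2+\frac1\ell\sum_{M''\text{ of type 1}}|\mathcal E(M'')|^2+\sum_{M''\text{ of type 2}}|\mathcal E(M'')|^2\Bigr).$$
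A lattice $M''$ of type 1 comes from at most $\ell+1$ lattices $M'$, because $M'$ contains $M''\cap\Q_\ell v$. A lattice $M''$ of type 2 determines $M'$ as the kernel of its projection modulo $\ell$. Since $M'$ determines $M$, integration gives
$$\int_{\mathcal S,\ \ell\nmid\iota}|\mathcal E|^2\ll\int_{\mathcal S^+,\ \ell\mid\iota}|\mathcal E|^2.$$
We sum over $\ell$ and use \eqref{primes}. \qed

\begin{lemma}\label{cusp}
Let $\mu(C)$ be the integral of $|E-E_N|^2$ over the part of $B(\Q)\backslash H(\A)$ where $C\leq c<2C$. Then $\mu(C)\ll D^\varepsilon C\Delta^{-2}$ for $D^{-2}\leq C\leq\Delta$, and $\mu(C)\ll C^4$ for $C\leq D^{-2}$.
\end{lemma}

\textbf{Proof.} We first show that $\mu(C)\ll D^\varepsilon$ for $C\asymp\Delta^2$. Here $\mu(C)$ is at most the integral over $[H]$ of $|E|^2$ times the number of isotropic lines with covolume in $[C,2C)$. By Lemma \ref{lines}(b) this number is $O(\Delta^8)$. It vanishes unless $b_1\gg\Delta^{-2}$, and it is at most 1 unless $b_2\ll\Delta^4$. The claim follows from \eqref{MS} and Lemma \ref{planes}.

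Next we expand $E-E_N$ along $[N]$. Its components are given by the characters $\psi(\xi\,\cdot)$ of the centre of $N$, with $\xi\in\Q^\times$, and by the characters $\psi(\tr\nu\,\cdot)$ of the abelianization, with $\nu\in K^\times$. The coordinates are the coefficients of $x$ and $e'$ in $ny$. Define the \emph{index} of a component at $h$ to be $j=j_0|\xi|\Nm\fa(h)$, respectively $j=j_0D\,\Nm(\nu\fa(h))$. For a suitable bounded integer $j_0$ composed of primes in $S_0$, the invariance of $E$ at the finite places shows that a component vanishes unless $j\in\Z$. Let $E_j$ be the sum of the components of index $j$, and let $\mu(C,j)$ be its contribution to $\mu(C)$.

In a left-invariant metric, the square of the frequency of such a component is $\asymp j^2/c^2$, respectively $\asymp j/(cD^{3/2})$. For $C\leq\Delta$ we conclude that
$$\sum_jj\,\mu(C,j)\ll CD^{3/2}\mu'(C),$$
where $\mu'(C)$ is the analogue of $\mu(C)$ for the first derivatives of $E$. The analogue for any fixed derivative is $\ll D$, by \eqref{MS} and Lemma \ref{lines}(b). Iterating, we get $\mu(C)\ll(CD^{3/2})^{20}D$, which proves the second assertion. We also see that the indices $j>D^{10}$ contribute $\ll CD^{-7}$.

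Now let $D^{-2}\leq C\leq\Delta$. Choose $P\asymp\Delta^2/C$ with $\tau\log P\in2\pi\Z$, so that \eqref{eigen} is at least $2\ell$ for $\ell\in[P,2P]$. In Iwasawa coordinates the sublattices of index $\ell$ fall into three groups, with diagonal parts $(\ell,1,1)$, $(1,\ell,1)$ and $(1,1,\ell)$. The groups have $\ell^2$, $\ell$ and $1$ members, and they multiply both $c$ and the index by $\ell$, $1$ and $\ell^{-1}$. For $\ell\nmid j$ the third group does not contribute, so
$$2\ell\,|E_j(h)|\leq\sum_{h'\text{ in the first group}}|E_{j\ell}(h')|+\sum_{h'\text{ in the second group}}|E_j(h')|.$$
A given $h'$ occurs for one $h$ in the first sum and for $\ell$ points $h$ in the second. Both sums therefore have operator norm at most $\ell$ on $L^2$, and we obtain $\mu(C,j)\leq\mu(C\ell,j\ell)$.

We sum this over $j\leq D^{10}$ and the split primes $\ell\nmid j$ in $[P,2P]$. Each $j\ell$ has $O(1)$ prime factors in this range, and $C\ell\asymp\Delta^2$. By \eqref{primes} and the first step, $\sum_{j\leq D^{10}}\mu(C,j)\ll D^\varepsilon/P$. \qed

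\section{Proof of Theorem \ref{thm3}}

Let $\tau\in I$, and let $u$ be given by \eqref{defu}. At generic points we have $u=E$. By \eqref{saving} and \eqref{MS}, they contribute $\ll D^\varepsilon X^{-1/4}$ to $\int_{[H]}\varphi u$. For the other points we use \eqref{trivial}, so we have to estimate the integral of $|u|^2\varrho$.

First consider the set $\mathcal S$ where $b_1\geq\Delta^{-2}$ and $b_2\leq\Delta^2$. Here $\varrho\ll D^\varepsilon\Delta^2$, and the sum in \eqref{defu} has $O(\Delta^4)$ terms. We apply Lemma \ref{planes} to $E$ on $\mathcal S$, and to $E_N$ on the part of the preimage of $\mathcal S$ where $c\leq\Delta$. In both cases the integral over $\mathcal S^+$ is $\ll D^\varepsilon$. This gives
$$\int_{\mathcal S}|u|^2\varrho\ll D^\varepsilon\Delta^{2+4-8}.$$

At a non-generic point outside $\mathcal S$ we have $b_1\leq\Delta$. By Lemma \ref{lines} there is exactly one line of covolume at most $\Delta$, and it is isotropic. So $u=E-E_N$, with the constant term taken at this line. By Lemma \ref{cusp} these points contribute
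$$\ll D^\varepsilon\sum_{D^{-2}\leq C\leq\Delta}\frac{C}{\Delta^2}\Bigl(1+\frac1C\Bigr)+\sum_{C\leq D^{-2}}DC^3\ll D^\varepsilon\Delta^{-1},$$
where $C$ runs over dyadic values. Altogether
$$\int_{[H]}\varphi u\ll D^{\varepsilon-\eta/4}.$$

If $|L(1/2)|\leq D^{1-\eta/4}$, we are done. Otherwise Lemma \ref{period} gives
$$L(1/2+i\tau)\ll D^{1-\eta/8+\varepsilon}\qquad\text{for all }\tau\in I.$$
Consider the function $D^{2s-1}L(s)$ on the disc $|s-1/2|<1/2$ slit along $1/2+iI$. The harmonic measure $\omega_0$ of the slit, seen from $s=1/2$, is a positive absolute constant. By \eqref{convex} and the two-constants theorem,
$$L(1/2)\ll D^{1-\omega_0\eta/8+\varepsilon}.$$
This proves Theorem \ref{thm3}, and hence Theorem \ref{thm1} and Corollary \ref{cor}, with $\delta=\omega_0\eta/9$. \qed

\end{document}
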